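\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{oldtheorem}{Theorem}
\renewcommand{\theoldtheorem}{\Alph{oldtheorem}}
\newcommand{\R}{\mathbb R}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\Ha}{\mathcal H^{n-1}}

\begin{document}

\title{\bf On Sylvester's problem for any number of points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $p_N(K)$ be the probability that $N\geq n+2$ independent uniform points of a convex body $K\subseteq\R^n$ are in convex position. We show that
$$p_N(K)\leq p_N(B_2^n),$$
and that only ellipsoids give equality. This was known for $N=n+2$ (Blaschke 1917, Groemer 1973) and for five points in the plane. The planar case is the upper bound conjectured by Marckert and Rahmani.

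We also show that $N^{2/(n-1)}p_N(K)^{1/N}$ converges in every dimension, and we express the limit through the largest affine surface area of a convex subset of $K$. B\'ar\'any proved this in the plane (1999) and left the case $n\geq 3$ open.
\end{abstract}

\section{Introduction}

Throughout, $n\geq 2$, $\|\cdot\|$ is the Euclidean norm of $\R^n$, $o$ is the origin and $e_1,\dots,e_n$ is the standard basis. We write $|\cdot|$ for Lebesgue measure in the dimension at hand, $B_2^n$ for the unit ball and $\omega_n$ for its volume. Convex bodies are compact and have interior points. A finite set is in \emph{convex position} if each of its points is a vertex of its convex hull. Given a convex body $K\subseteq\R^n$ and independent uniform random points $X_1,\dots,X_N$ of $K$, we put
$$p_N(K)=\mathbb P\big(X_1,\dots,X_N\text{ are in convex position}\big).$$
This number is affinely invariant, and equals $1$ if $N\leq n+1$. Sylvester's four point problem asks for the extreme values of $p_4$ in the plane. For the smallest nontrivial number of points, the maximizers were found by Blaschke \cite{Bla} if $n=2$, and by Groemer \cite{Gro73} in general.

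\begin{oldtheorem}[Blaschke, Groemer]\label{thm-BG}
Every convex body $K\subseteq\R^n$ satisfies $p_{n+2}(K)\leq p_{n+2}(B_2^n)$, and equality characterizes ellipsoids.
\end{oldtheorem}

The proof rests on the fact that $1-p_{n+2}(K)$ is a multiple of the mean volume of a random simplex. For larger $N$, there are formulas for parallelograms and triangles (Valtr \cite{Val95,Val96}) and for the disc (Marckert \cite{Mar}). Marckert and Rahmani \cite{MaR} treated five points in the plane, and proposed the following.

\begin{conjecture}[Marckert, Rahmani]\label{conj}
For every convex body $K\subseteq\R^2$ and every $N\geq 4$, one has $p_N(K)\leq p_N(B_2^2)$.
\end{conjecture}

We prove this in all dimensions.

\begin{theorem}\label{thm-Sylvester}
If $K\subseteq\R^n$ is a convex body and $N\geq n+2$, then
$$p_N(K)\leq p_N(B_2^n).$$
Equality holds exactly when $K$ is an ellipsoid.
\end{theorem}

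The argument gives more. For $1\leq k\leq N$, let $p_{N,k}(K)$ be the probability that $X_1,\dots,X_k$ are all vertices of $\conv\{X_1,\dots,X_N\}$, so that $p_{N,N}=p_N$.

\begin{theorem}\label{thm-main}
If $K\subseteq\R^n$ is a convex body, $N\geq n+2$ and $1\leq k\leq N$, then
\begin{equation}\label{eq-main}
p_{N,k}(K)\leq p_{N,k}(B_2^n).
\end{equation}
Equality holds exactly when $K$ is an ellipsoid.
\end{theorem}

The $k$th factorial moment of the number of vertices of $\conv\{X_1,\dots,X_N\}$ is $\frac{N!}{(N-k)!}\,p_{N,k}(K)$. Hence ellipsoids maximize every positive integer moment of the vertex number. For the mean, this is Groemer's theorem \cite{Gro74} combined with Efron's identity \cite{Efr}.

In outline, the proof resembles the solution of Ball's Santal\'o-type conjecture by B\"or\"oczky, Patsalos, Saroglou \cite{BPS}, which builds on Lehec \cite{Leh}. They single out a direction, split a linearly invariant integral into exponentially many terms, each a product of two volumes, and apply the Pr\'ekopa-Leindler inequality. That inequality controls only geometric means, so the crux is the summation, and they make it possible by choosing a Yao-Yao equipartition. A similar sum arises in the space of the heights of the random points, where the terms record which points are upper and which are lower vertices. (In the plane, this splitting is used in \cite{MaR}.) The summation is handled differently. Our partition is dictated by the problem and cannot be balanced, so no Yao-Yao partition appears. Instead, we recognize the whole sum as a single mixed volume.

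We turn to large $N$. The affine surface area of a convex body $C$ is
$$\Omega(C)=\int_{\partial C}\kappa_C^{\frac1{n+1}}\,d\Ha,$$
where $\kappa_C$ is the generalized Gaussian curvature; we set $\Omega(C)=0$ if $C$ has no interior points. As $\Omega$ is upper semicontinuous (Lutwak \cite{Lut}), it attains a maximum $\Omega^*(K)>0$ on the compact convex subsets of $K$. The next results are from B\'ar\'any \cite{Bar99} and \cite{Bar01}, respectively.

\begin{oldtheorem}[B\'ar\'any]\label{thm-Barany}
Let $K\subseteq\R^n$ be a convex body.
\begin{itemize}
\item[(i)] If $n=2$, then $N^2p_N(K)^{1/N}$ tends to $\frac{e^2}4\,\Omega^*(K)^3/|K|$.
\item[(ii)] For every $n$, the sequence $N^{\frac2{n-1}}p_N(K)^{1/N}$ stays between two positive constants.
\end{itemize}
\end{oldtheorem}

In the plane, \cite{Bar99} also provides a limit shape. The existence of the limit for $n\geq 3$ was left open in these papers, and our second result settles it.

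\begin{theorem}\label{thm-limit}
There is a constant $c_n>0$ such that every convex body $K\subseteq\R^n$ satisfies
$$\lim_{N\to\infty}N^{\frac2{n-1}}\,p_N(K)^{\frac1N}=c_n\,\frac{\Omega^*(K)^{\frac{n+1}{n-1}}}{|K|}.$$
Moreover, let $\varepsilon>0$ and condition $X_1,\dots,X_N$ to be in convex position. Then, with probability tending to $1$, their convex hull is within Hausdorff distance $\varepsilon$ of a convex body $C\subseteq K$ with $\Omega(C)=\Omega^*(K)$.
\end{theorem}

Together with the stability of the Blaschke-Santal\'o inequality from \cite{BPS}, this shows that the gap in Theorem~\ref{thm-Sylvester} is exponential in $N$. Below, $K^\circ$ is the polar body, and $A(K,E)$ is the volume of the symmetric difference of the dilates of $K$ and $E$ of volume one.

\begin{corollary}\label{cor-stab}
For every convex body $K=-K$ in $\R^n$ one can find an ellipsoid $E=-E$ with
$$\lim_{N\to\infty}\left(\frac{p_N(K)}{p_N(B_2^n)}\right)^{\frac{n-1}N}\leq\frac{|K|\cdot|K^\circ|}{\omega_n^2}\leq 1-\theta_nA(K,E)^2,$$
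where $\theta_n>0$ depends only on $n$.
\end{corollary}

\noindent{\bf Remark.} Marckert and Rahmani also conjecture that triangles minimize $p_N$ in the plane. We do not prove this. Nor do we determine $c_n$, or decide whether the maximizer $C$ is unique, for $n\geq 3$.\\

Sections~\ref{secSums}, \ref{secVertices} and \ref{secProof} contain the proof of Theorems~\ref{thm-Sylvester} and \ref{thm-main}. The asymptotic statements are proved in Sections~\ref{secParaboloid}, \ref{secCharts} and \ref{secLimit}.

\section{Sums of products of coordinate projections}
\label{secSums}

We use the following consequence of the Alexandrov-Fenchel inequality (see Schneider \cite[Theorem~7.4.5]{Sch}). Here $V$ is the mixed volume, and $M[m]$ stands for $m$ copies of $M$.

\begin{oldtheorem}[General Brunn-Minkowski theorem]\label{thm-GBM}
Let $1\leq m\leq q$, and let $Q_1,\dots,Q_{q-m}\subseteq\R^q$ be nonempty compact convex sets. Then $M\mapsto V(M[m],Q_1,\dots,Q_{q-m})^{1/m}$ is concave with respect to Minkowski combinations of nonempty compact convex sets $M\subseteq\R^q$.
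\end{oldtheorem}

For a finite set $I$ and $S\subseteq I$, let $\pi_S:\R^I\to\R^S$ be the coordinate projection. The one point space $\R^\emptyset$ has volume $1$. For nonempty compact convex $M^+,M^-\subseteq\R^I$, put
$$\Phi_I(M^+,M^-)=\sum_{S\subseteq I}|\pi_SM^+|\cdot|\pi_{I\setminus S}M^-|.$$
If $M^\pm$ are anti-blocking, this sum is the volume of $M^+-M^-$ (see Chappell, Friedl, Sanyal \cite{CFS} and Artstein-Avidan, Sadovsky, Sanyal \cite{ASS}). Our sets are not of this kind, so we double the dimension.

\begin{lemma}\label{lem-Phi}
The functional $\Phi_I$ is increasing under inclusion, and log-concave under Minkowski combinations of pairs $(M^+,M^-)$. If $i\in I$, $I'=I\setminus\{i\}$ and $s\geq 0$, then
\begin{equation}\label{eq-segment}
\Phi_I(M^++s[o,e_i],M^-)=\Phi_I(M^+,M^-)+s\,\Phi_{I'}(\pi_{I'}M^+,\pi_{I'}M^-).
\end{equation}
\end{lemma}

\begin{proof}
Monotonicity is clear, and we may assume that $I=\{1,\dots,m\}$ with $m\geq 1$. In $\R^I\times\R^I$, consider the squares $Q_i=[o,(e_i,o)]+[o,(o,e_i)]$. For orthonormal $u_1,\dots,u_m\in\R^{2m}$, the mixed volume $V(M[m],[o,u_1],\dots,[o,u_m])$ is $m!/(2m)!$ times the volume of the projection of $M$ onto $\{u_1,\dots,u_m\}^\perp$ (see \cite[Theorem~5.3.1]{Sch}). Expanding each $Q_i$ by Minkowski linearity gives
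$$V\big((M^+\times M^-)[m],Q_1,\dots,Q_m\big)=\frac{m!}{(2m)!}\,\Phi_I(M^+,M^-).$$
Cartesian products commute with Minkowski combinations, so $\Phi_I^{1/m}$ is concave by Theorem~\ref{thm-GBM}. Finally, adding $s[o,e_i]$ to $M^+$ leaves $\pi_SM^+$ unchanged if $i\notin S$, and increases its volume by $s|\pi_{S\setminus\{i\}}M^+|$ if $i\in S$. This is \eqref{eq-segment}.
\end{proof}

\section{Upper and lower vertices}
\label{secVertices}

From now on $d=n-1$, and points of $\R^n$ are written as $(x,y)\in\R^d\times\R$. Let $D$ be the interior of the projection of a convex body $K$ to $\R^d$. Over $x\in D$, the fibre of $K$ is $[g(x),f(x)]$, where $f$ is concave, $g$ is convex and $g<f$. Put $\ell=(f-g)/2$ and $\mu=(f+g)/2$, and for $t\in[-1,1]$ let
$$f_t=t\mu+\ell=\tfrac{1+t}2f-\tfrac{1-t}2g,\qquad g_t=t\mu-\ell=\tfrac{1+t}2g-\tfrac{1-t}2f.$$
Then $f_t$ is concave and $g_t$ is convex. The convex body $K_t$ between their graphs has volume $|K|$. Here $K_1=K$, $K_0$ is the Steiner symmetral of $K$, and $K_{-t}$ is the mirror image of $K_t$.

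In this section, $I$ and $J\neq\emptyset$ are disjoint finite sets, and $x_j\in D$, $j\in I\cup J$, are distinct points with
\begin{equation}\label{eq-admissible}
x_i\in\conv\{x_j:j\in J\}\qquad\text{for all }i\in I.
\end{equation}
Let $F_{I,J}(t)$ be the measure of the set of those $y\in\prod_{j\in I\cup J}[g_t(x_j),f_t(x_j)]$ for which every $(x_i,y_i)$, $i\in I$, is a vertex of $\conv\{(x_j,y_j):j\in I\cup J\}$.

For $J\subseteq L\subseteq I\cup J$, let $[\underline y_L(x),\overline y_L(x)]$ be the fibre of $\conv\{(x_j,y_j):j\in L\}$ over $x\in\conv\{x_j:j\in J\}$. Explicitly,
\begin{equation}\label{eq-envelope}
\overline y_L(x)=\max\Big\{\sum_{j\in L}\lambda_jy_j:\ \lambda_j\geq0,\ \sum_{j\in L}\lambda_j=1,\ \sum_{j\in L}\lambda_jx_j=x\Big\},
\end{equation}
and $\underline y_L(x)$ is the corresponding minimum. In particular, $\overline y_L(x)$ is a convex and $\underline y_L(x)$ a concave function of the heights $y_j$.

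Let $W_t=\prod_{j\in J}[g_t(x_j),f_t(x_j)]$. Once $z\in W_t$ is fixed, we extend each $y\in\R^S$, $S\subseteq I$, by $y_j=z_j$ for $j\in J$, and define the compact convex sets
\begin{align*}
M_S^+(t,z)&=\{y\in\R^S:\ \overline y_{S\cup J}(x_i)\leq y_i\leq f_t(x_i)\text{ for }i\in S\},\\
M_S^-(t,z)&=\{y\in\R^S:\ g_t(x_i)\leq y_i\leq\underline y_{S\cup J}(x_i)\text{ for }i\in S\}.
\end{align*}

\begin{lemma}\label{lem-split}
For $z\in W_t$ and $S\subseteq I$, we have $\pi_SM_I^\pm(t,z)=M_S^\pm(t,z)\neq\emptyset$. Moreover,
\begin{equation}\label{eq-split}
F_{I,J}(t)=\int_{W_t}\Phi_I\big(M_I^+(t,z),M_I^-(t,z)\big)\,dz.
\end{equation}
\end{lemma}

\begin{proof}
We fix $t$ and $z$ and omit them from the notation. Discarding points can only lower the upper envelope, so $\pi_SM_I^+\subseteq M_S^+$. Conversely, let $y\in M_S^+$ and set $y_i=\overline y_{S\cup J}(x_i)$ for $i\in I\setminus S$. This does not change the upper envelope, and the new heights are at most $f_t(x_i)$ because $f_t$ is concave. Hence the extended vector lies in $M_I^+$. Taking $S=\emptyset$ shows that $M_I^+\neq\emptyset$. The sets $M_S^-$ are handled in the same way.

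Put $L=I\cup J$. For $i\in I$, the point $(x_i,y_i)$ is a vertex exactly when
$$y_i>\overline y_{L\setminus\{i\}}(x_i)\qquad\text{or}\qquad y_i<\underline y_{L\setminus\{i\}}(x_i).$$
We speak of an upper and a lower vertex, respectively; the two cases exclude each other. For $S\subseteq I$ and $T=I\setminus S$, let $E_S$ be the set of $y\in\prod_{i\in I}[g_t(x_i),f_t(x_i)]$ for which the indices in $S$ give upper vertices and those in $T$ give lower vertices. Clearly $E_S\subseteq M_S^+\times M_T^-$.

Now let $y\in M_S^+\times M_T^-$. For $i\in T$ we have $y_i\leq\underline y_J(x_i)\leq\overline y_J(x_i)\leq f_t(x_i)$. So $y_i$ lies in the required interval, and adding the points indexed by $T$ does not change the upper envelope of any family containing $J$. Consequently,
$$\overline y_{L\setminus\{i\}}(x_i)=\overline y_{(S\cup J)\setminus\{i\}}(x_i)\leq y_i\qquad\text{for }i\in S.$$
The left side does not depend on $y_i$, so the inequality is strict for almost every $y$. The symmetric statements hold with the roles of $S$ and $T$ exchanged. Thus $|E_S|=|M_S^+|\cdot|M_T^-|$. Summing over $S$ and integrating over $z$ gives \eqref{eq-split}.
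\end{proof}

The second part of the next statement will take care of the equality case.

\begin{proposition}\label{prop-F}
\begin{itemize}
\item[(i)] The function $F_{I,J}$ is even and log-concave on $[-1,1]$, hence nonincreasing on $[0,1]$, and $F_{I,J}(0)>0$.
\item[(ii)] If $F_{I,J}$ is constant near $0$ and $i\in I$, then $F_{I\setminus\{i\},J}$ is constant near $0$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Evenness follows from the reflection $y\mapsto-y$. By \eqref{eq-envelope}, and since $f_t,g_t$ are affine in $t$, the two sets
$$\{(t,z,y):\ |t|\leq1,\ z\in W_t,\ y\in M_I^\pm(t,z)\}$$
are convex. Thus $M_I^\pm$, evaluated at a convex combination of two parameters $(t,z)$, contains the corresponding Minkowski combination. By Lemma~\ref{lem-Phi}, the integrand in \eqref{eq-split} is log-concave on the convex set $\{(t,z):|t|\leq1,\ z\in W_t\}$. Marginals of log-concave functions are log-concave (Pr\'ekopa \cite{Pre}), so $F_{I,J}$ is log-concave. For small $\varepsilon>0$, the points $(x_j,-\varepsilon\|x_j\|^2)$ lie in the interior of $K_0$ and are in convex position. Both properties survive small changes of the heights, so $F_{I,J}(0)>0$.

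(ii) Put $I'=I\setminus\{i\}$. In the argument for (i), we may replace $M_I^+(t,z)$ by $M_I^+(t,z)+s[o,e_i]$, treating $s\geq0$ as a further parameter. By \eqref{eq-segment} and Lemma~\ref{lem-split}, this shows that
$$G(t,s)=F_{I,J}(t)+sF_{I',J}(t)$$
is log-concave on $[-1,1]\times[0,\infty)$. Suppose that $F_{I,J}=c>0$ on $(-\tau,\tau)$. For $|t|<\tau$, the inequality $G(t/2,s)^2\geq G(0,2s)G(t,0)$ reads
$$\big(c+sF_{I',J}(t/2)\big)^2\geq c\big(c+2sF_{I',J}(0)\big).$$
Comparing the terms of first order in $s$ gives $F_{I',J}(t/2)\geq F_{I',J}(0)$. The reverse inequality holds by (i).
\end{proof}

\section{Proof of Theorem~\ref{thm-Sylvester} and Theorem~\ref{thm-main}}
\label{secProof}

Theorem~\ref{thm-Sylvester} is the case $k=N$ of Theorem~\ref{thm-main}.

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\mathbf x=(x_1,\dots,x_N)\in D^N$ have distinct entries. Let $I$ consist of those $i\leq k$ for which $x_i$ is not a vertex of $\conv\{x_1,\dots,x_N\}$, and let $J=\{1,\dots,N\}\setminus I$. Then \eqref{eq-admissible} holds. If $j\leq k$ belongs to $J$, then $(x_j,y_j)$ is a vertex whatever the heights are. Writing $F_{\mathbf x}=F_{I,J}$, we obtain
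\begin{equation}\label{eq-Fubini}
|K|^N\,p_{N,k}(K_t)=\int_{D^N}F_{\mathbf x}(t)\,d\mathbf x.
\end{equation}
Proposition~\ref{prop-F}(i) gives $p_{N,k}(K)\leq p_{N,k}(K_0)$. Any direction can be taken as the vertical one, so no Steiner symmetrization decreases $p_{N,k}$. The functional $p_{N,k}$ is continuous, because $|K|^Np_{N,k}(K)$ is the measure of the intersection of $K^N$ with a fixed Borel set. A suitable sequence of successive Steiner symmetrals of $K$ converges to a ball (see \cite[Section~10.3]{Sch}), and \eqref{eq-main} follows.\\

Ellipsoids give equality by affine invariance. Conversely, assume equality in \eqref{eq-main}, and choose any vertical direction. Then $p_{N,k}(K)=p_{N,k}(K_0)$. By \eqref{eq-Fubini} and Proposition~\ref{prop-F}(i), $F_{\mathbf x}$ is constant for almost every $\mathbf x$. We shall deduce that $\mu$ is affine.

Put $q=N-n\geq2$. Consider an $\mathbf x$ for which $F_{\mathbf x}$ is constant and $x_1,\dots,x_q$ lie in the interior of the $d$-simplex $\Delta=\conv\{x_{q+1},\dots,x_N\}$. Then $I=\{1,\dots,\min(k,q)\}$. For $i\leq q$ and an index set $L\supseteq\{q+1,\dots,N\}$ with $i\notin L$, let $H_{i,L}(t)$ be the measure of the set of heights in $\prod_{j\in L\cup\{i\}}[g_t(x_j),f_t(x_j)]$ for which the $i$th point lies in the convex hull of the points indexed by $L$. By \eqref{eq-envelope}, $\psi(y)=\overline y_L(x_i)-\underline y_L(x_i)$ is a seminorm on $\R^L$, and
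\begin{equation}\label{eq-H}
H_{i,L}(t)=\int_W\psi(y+t\mu_L)\,dy,\qquad W=\prod_{j\in L}[-\ell(x_j),\ell(x_j)],\quad\mu_L=(\mu(x_j))_{j\in L}.
\end{equation}
In particular, $H_{i,L}$ is even and convex, so it is smallest at $0$.

We claim that $H_{1,L}$ is constant near $0$ for some $L\supseteq\{q,\dots,N\}$. If $k<q$, we apply Proposition~\ref{prop-F}(ii) repeatedly to find that $F_{\{1\},J}$ is constant near $0$. As $F_{\{1\},J}+H_{1,J}$ does not depend on $t$, we can take $L=J$. If $k\geq q$, then $J=\{q+1,\dots,N\}$, and we find in the same way that $F_{\{1,q\},J}$ is constant near $0$. Among $n+2$ points that affinely span $\R^n$, at most one fails to be a vertex. Hence
$$F_{\{1,q\},J}+H_{1,J\cup\{q\}}+H_{q,J\cup\{1\}}$$
does not depend on $t$. The last two terms are both smallest at $0$, so we can take $L=J\cup\{q\}$.

For this $L$ and small $t>0$, formula \eqref{eq-H} shows that the continuous nonnegative function $\psi(y+t\mu_L)+\psi(y-t\mu_L)-2\psi(y)$ has integral zero over $W$. Evaluating at $y=o$ gives $\psi(\mu_L)=0$. So the fibre length of $\conv\{(x_j,\mu(x_j)):j\in L\}$, a nonnegative concave function on $\Delta$, vanishes at the interior point $x_1$. It therefore vanishes identically. This means that $\mu(x_q)$ is the value at $x_q$ of the affine function that agrees with $\mu$ at the vertices of $\Delta$.

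This holds for almost every $\mathbf x$ of the type considered. By continuity, $\mu$ is affine on every $d$-simplex contained in $D$, and hence on $D$. Thus, in every direction, the midpoints of the parallel chords of $K$ lie in a hyperplane. This property characterizes ellipsoids (see \cite[Theorem~10.2.1]{Sch}).
\end{proof}

\section{Convex position under a paraboloid}
\label{secParaboloid}

Put $\alpha=\frac{n-1}{n+1}$. For a measurable family $\cF$ of finite subsets of $\R^n$, let
$$a_N(\cF)=\frac1{N!}\big|\{(z_1,\dots,z_N)\in(\R^n)^N:\{z_1,\dots,z_N\}\in\cF\}\big|,\qquad Z_\lambda(\cF)=\sum_{N\geq0}a_N(\cF)\lambda^N,$$
where $a_0(\cF)$ is $1$ if $\emptyset\in\cF$ and $0$ otherwise. The following rules are immediate.
\begin{itemize}
\item[(Z1)] If each member of $\cF$ is a disjoint union $Y_1\cup\dots\cup Y_m$ with $Y_i\in\cF_i$, then $Z_\lambda(\cF)\leq\prod_iZ_\lambda(\cF_i)$.
\item[(Z2)] If $\cF_1,\dots,\cF_m$ consist of subsets of pairwise disjoint regions, and all unions $Y_1\cup\dots\cup Y_m$ with $Y_i\in\cF_i$ belong to $\cF$, then $Z_\lambda(\cF)\geq\prod_iZ_\lambda(\cF_i)$, coefficient by coefficient.
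\item[(Z3)] If a diffeomorphism $\Psi$ multiplies all volumes by $v$, then $Z_\lambda(\Psi\cF)=Z_{v\lambda}(\cF)$.
\end{itemize}

Let $\cF(K)$ be the family of finite subsets of $K$ in convex position, so that $a_N(\cF(K))=|K|^Np_N(K)/N!$. Since $1+\frac2{n-1}=\frac1\alpha$, Theorem~\ref{thm-Sylvester} and Theorem~\ref{thm-Barany}(ii) for the ball give $a_N(\cF(K))\leq(C'|K|)^N/(N!)^{1/\alpha}$ with $C'$ depending only on $n$. Using $\sum u_N^{1/\alpha}\leq(\sum u_N)^{1/\alpha}$, we obtain
\begin{equation}\label{eq-crude}
\log Z_\lambda(\cF(K))\leq C_n(\lambda|K|)^\alpha
\end{equation}
for every bounded convex set $K$ and every $\lambda>0$.

Let $\Pi=\{(x,y):y\leq-\|x\|^2\}$ and $\square=(-1,1)^d$. For an open cube $U=c+r\square$, let $\cP(U)$ be the family of finite sets $Y\subseteq\Pi$ with the following property: for each $z\in Y$ there is an affine function $a$ on $\R^d$ such that
\begin{equation}\label{eq-model}
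Y\cap\{(x,y):y\geq a(x)\}=\{z\}\qquad\text{and}\qquad\{x:a(x)\leq-\|x\|^2\}\subseteq U.
\end{equation}
This condition is semialgebraic, hence measurable. Such a $Y$ is in convex position, and it lies in the convex hull of the part of $\partial\Pi$ over $U$. If $a$ satisfies \eqref{eq-model}, then
\begin{equation}\label{eq-square}
-\|x\|^2-a(x)=\rho^2-\|x-b\|^2
\end{equation}
for some $\rho\geq0$ and $b\in\R^d$, and the second set in \eqref{eq-model} is the closed ball $B(b,\rho)$.

\begin{lemma}\label{lem-model}
There are $\gamma,\beta\in(0,\infty)$, depending only on $n$, such that for all $r>0$ and $j\geq1$,
$$\lim_{\lambda\to\infty}\lambda^{-\alpha}\log Z_\lambda(\cP(r\square))=2^{d+\alpha}\gamma r^d\qquad\text{and}\qquad a_j(\cP(r\square))\geq\big(\beta r^{n+1}j^{-1/\alpha}\big)^j.$$
\end{lemma}

\begin{proof}
Let $w(\lambda)=\log Z_\lambda(\cP(\square))$. The affine map
$$(x,y)\mapsto\big(c+rx,\ r^2y-2r\langle c,x\rangle-\|c\|^2\big)$$
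preserves $\Pi$, has determinant $r^{n+1}$, and maps $\cP(\square)$ onto $\cP(c+r\square)$. By (Z3), it suffices to treat $r=1$.

Cut $\square$ into $m^d$ congruent open cubes $U_i$. By \eqref{eq-model}, any union of sets $Y_i\in\cP(U_i)$ belongs to $\cP(\square)$. Hence (Z2) gives $w(\lambda)\geq m^dw(\lambda m^{-n-1})$. Fix $\lambda_0>0$ and take $m=\lfloor(\lambda/\lambda_0)^{1/(n+1)}\rfloor$. As $w$ is increasing, we get $\liminf_{\lambda\to\infty}\lambda^{-\alpha}w(\lambda)\geq\lambda_0^{-\alpha}w(\lambda_0)$. Therefore $\lambda^{-\alpha}w(\lambda)$ converges to its supremum. This supremum is finite by \eqref{eq-crude}, and positive because $a_1(\cP(\square))>0$.

For the second assertion, take $m=\lceil j^{1/d}\rceil\leq2j^{1/d}$ and place one point over each of $j$ fixed cubes $U_i$. This gives $a_j(\cP(\square))\geq(a_1(\cP(\square))\,m^{-n-1})^j$.
\end{proof}

\section{Convex position near a given convex body}
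\label{secCharts}

We now cover most of the boundary of a convex body by pieces that look like $\partial\Pi$. Such localizations are customary for affine surface area (compare Ludwig, Reitzner \cite{LuR}), and lower bounds from points in disjoint caps go back to \cite{Bar01}. We first dispose of the uncovered part.

\begin{lemma}\label{lem-rest}
For every convex body $C$ and every $\delta>0$, there is $\tau>0$ such that each compact $R\subseteq\partial C$ with $\Ha(R)\leq\tau$ is covered by finitely many bounded open convex sets $V_j$ with $\sum_j|V_j|^\alpha\leq\delta$.
\end{lemma}

\begin{proof}
The boundary of $C$ is a finite union of pieces, each of which is, in suitable orthonormal coordinates, the graph over a closed cube $Q\subseteq\R^d$ of a function $\varphi$ that is concave and Lipschitz near $Q$. We may assume that $R$ lies in one piece. Its projection $R'\subseteq Q$ then has $|R'|\leq\tau$. The implied constants below depend only on $C$.

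Let $s>0$ be small. The points $c\in s\mathbb Z^d$ for which $c+s\square$ meets $Q$ form a rectangular array. For each of them, let $l_c\geq\varphi$ be an affine function with $l_c(c)=\varphi(c)$, and put
$$h_c=s^2+\sum_{i=1}^d\big(2\varphi(c)-\varphi(c+dse_i)-\varphi(c-dse_i)\big).$$
The function $l_c-\varphi$ is convex and nonnegative. Its values at the points $c\pm dse_i$ add up to $h_c-s^2$, and the convex hull of these points contains $c+s\square$. So the graph of $\varphi$ over $c+s\square$ lies in
$$V_c=\{(x,y):x\in c+s\square,\ |y-l_c(x)|<h_c\}.$$
Along each row of the array in direction $e_i$, the $i$th summands telescope to at most $2d$ differences of size $O(s)$. There are $O(s^{1-d})$ rows, so $\sum_ch_c=O(s^{2-d})$ and $\sum_c|V_c|=O(s^2)$.

Since $R'$ is compact, at most $2\tau s^{-d}$ of the cubes $c+s\square$ meet $R'$ once $s$ is small. By H\"older's inequality and $d(1-\alpha)=2\alpha$, the sum of $|V_c|^\alpha$ over these cubes is at most $(2\tau s^{-d})^{1-\alpha}\,O(s^{2\alpha})=O(\tau^{1-\alpha})$.
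\end{proof}

\begin{proposition}\label{prop-local}
Let $C\subseteq\R^n$ be a nonempty compact convex set, and let $\varepsilon>0$.
\begin{itemize}
\item[(i)] There is a neighbourhood of $C$ in the Hausdorff metric such that the family $\mathcal N$ of finite sets in convex position, whose convex hull belongs to this neighbourhood, satisfies
$$\limsup_{\lambda\to\infty}\lambda^{-\alpha}\log Z_\lambda(\mathcal N)\leq\gamma\,\Omega(C)+\varepsilon.$$
\item[(ii)] If $\Omega(C)>0$, then $Z_\lambda(\cF(C))\geq Z^0(\lambda)Z^1(\lambda)$ coefficient by coefficient, where $Z^0$ and $Z^1$ are power series with nonnegative coefficients and the following properties. The limit of $\lambda^{-\alpha}\log Z^1(\lambda)$ exists, is finite and is at least $\gamma\,\Omega(C)-\varepsilon$. Moreover, $Z^0(0)=1$, and for some $\beta_0>0$ and all $j\geq1$, the $j$th coefficient of $Z^0$ is at least $(\beta_0j^{-1/\alpha})^j$.
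\end{itemize}
\end{proposition}

\begin{proof}
If $C$ has no interior points, then (i) follows by applying \eqref{eq-crude} to a small parallel body of $C$. So let $C$ be a convex body. We choose the vertical direction so that the surface area measure of $C$ vanishes on $e_n^\perp$, and we define $D,f,g,\mu$ for $C$ as in Section~\ref{secVertices}. The graphs of $f$ and $g$ over $D$ then cover $\partial C$ up to an $\Ha$-null set. Their contributions to $\Omega(C)$ are $\int_D\zeta_f$ and $\int_D\zeta_{-g}$, where $\zeta_f=\det(-\nabla^2f)^{1/(n+1)}$. Let $0<\delta<\frac1{10}$. Constants implied by $O(\cdot)$ depend only on $C$.\\

\noindent\emph{Charts.} By the theorems of Alexandrov and Lebesgue, almost every $x_0\in D$ is a Lebesgue point of $\zeta_f$ at which $f$ has a second order Taylor expansion. At such a point, put $H=\eta\,\mathrm{Id}-\frac12\nabla^2f(x_0)$. Here $\eta=0$ if $\zeta_f(x_0)>0$, and otherwise $\eta>0$ is so small that $\det(2H)^{1/(n+1)}\leq\delta$. In both cases $H$ is positive definite. For $r>0$, define the chart
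$$\Psi(\xi,\upsilon)=\big(x_0+v,\ f(x_0)+\langle\nabla f(x_0),v\rangle+\eta\|v\|^2+r^2\upsilon\big),\qquad v=rH^{-1/2}\xi,$$
and put
$$U=x_0+rH^{-1/2}\square,\qquad \mathcal O=\{(x,y):x\in U,\ y>\mu(x)\},\qquad\sigma=\det(2H)^{\frac1{n+1}}|U|.$$
The map $\Psi$ is affine if $\eta=0$. It always multiplies volumes by the constant $r^{n+1}(\det H)^{-1/2}$, whose $\alpha$th power is $2^{-d-\alpha}\sigma$. By (Z3) and Lemma~\ref{lem-model}, for all $s>0$ and $h\in\R$,
\begin{equation}\label{eq-chart-rate}
\lim_{\lambda\to\infty}\lambda^{-\alpha}\log Z_\lambda\big(\Psi(\cP(s\square)+he_n)\big)=\gamma s^d\sigma.
\end{equation}
The map $\Psi^{-1}$ takes the graph of any concave function $\varphi$ to the graph of a concave function, which we call $\tilde\varphi$. For all small $r$, we have:
\begin{itemize}
\item[(a)] $\tilde f$ is defined on $2\overline\square$, and $|\tilde f(\xi)+\|\xi\|^2|\leq\delta^2$ there;
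\item[(b)] $f-\mu>2r^2$ on $\overline U$;
\item[(c)] $\sigma\leq\delta$ and $|\sigma-\int_U\zeta_f|\leq2\delta|U|$.
\end{itemize}

Vitali's covering theorem, in the form that allows the shape of the sets to depend on the point (see Saks \cite[Chapter~IV]{Sak}), yields countably many such charts whose sets $\overline U$ are disjoint and cover almost all of $D$. We do the same for the lower graph, after reflecting in $e_n^\perp$. Keeping sufficiently many charts of both kinds, we obtain a finite family $(\Psi_i,\mathcal O_i,\sigma_i)$ such that the open sets $\mathcal O_i$ are pairwise disjoint,
\begin{equation}\label{eq-sigma}
\sum_i\sigma_i=\Omega(C)+O(\delta),
\end{equation}
and Lemma~\ref{lem-rest} applies to the compact set $R=\partial C\setminus\bigcup_i\mathcal O_i$. Let $V_j$ be the sets which that lemma provides. The charts that are not affine contribute at most $2\delta|D|$ to \eqref{eq-sigma}. By symmetry, we give the remaining arguments for upper charts only.\\

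\noindent\emph{Proof of (i).} Let $Y$ be in convex position, and let $f_Y$ describe the upper boundary of $\conv Y$. If $\conv Y$ is close enough to $C$, then $Y$ lies in the neighbourhood $\bigcup_i\mathcal O_i\cup\bigcup_jV_j$ of $\partial C$. Moreover, for each chart, $Y\cap\mathcal O_i$ then lies on the graph of $f_Y$, and $|\tilde f_Y(\xi)+\|\xi\|^2|\leq2\delta^2$ on $2\overline\square$. We claim that
\begin{equation}\label{eq-upper-model}
Y':=\Psi_i^{-1}(Y\cap\mathcal O_i)-2\delta^2e_n\in\cP((1+6\delta)\square).
\end{equation}
Clearly $Y'\subseteq\Pi$. Let $z\in Y'$ lie over $\xi_0\in\square$. Since $z$ comes from an upper vertex of $\conv Y$ and $\eta\geq0$, there is an affine function $a\geq\tilde f_Y-2\delta^2$ with equality only at $\xi_0$. This gives the first condition in \eqref{eq-model}. The function $-\|\xi\|^2-a(\xi)$ is nonnegative at $\xi_0$, and at most $4\delta^2$ on $2\overline\square$. Write it as in \eqref{eq-square}, so that $\xi_0\in B(b,\rho)$. If $\rho>3\delta$, then some $\xi\in[\xi_0,b]$ has $\|\xi-\xi_0\|\leq3\delta$ and $\|\xi-b\|\leq\rho-3\delta$. This $\xi$ lies in $2\square$, and the function exceeds $9\delta^2$ there, which is impossible. Hence $B(b,\rho)\subseteq B(\xi_0,6\delta)$, and \eqref{eq-upper-model} follows.

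We distribute the remaining points of $Y$ among the sets $V_j$. Then (Z1), \eqref{eq-crude}, \eqref{eq-chart-rate} and \eqref{eq-sigma} give
$$\limsup_{\lambda\to\infty}\lambda^{-\alpha}\log Z_\lambda(\mathcal N)\leq\gamma(1+6\delta)^d\sum_i\sigma_i+C_n\delta=\gamma\,\Omega(C)+O(\delta).$$

\noindent\emph{Proof of (ii).} We use only the affine charts, and put $\mathcal L_i=\Psi_i\big(\cP((1-2\delta)\square)-\delta^2e_n\big)$. Let $z\in Y\in\cP((1-2\delta)\square)$, and let $a,b,\rho$ be as in \eqref{eq-model} and \eqref{eq-square}. By (a), the point $z-\delta^2e_n$ lies on or below the graph of $\tilde f$, and
$$\tilde f(\xi)-\big(a(\xi)-\delta^2\big)\leq\rho^2+2\delta^2-\|\xi-b\|^2\leq2\qquad\text{on }2\overline\square.$$
The convex set $\{\tilde f\geq a-\delta^2\}$ contains the projection of $z$, and it meets $2\overline\square$ only inside $B(b,\rho+2\delta)\subseteq\square$. Therefore it is contained in $\square$. In view of (b), the half-space $\Psi_i(\{\upsilon\geq a(\xi)-\delta^2\})$ meets $\{(x,y):x\in D,\ y\leq f(x)\}$ only inside $\mathcal O_i$.

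Thus each member of $\mathcal L_i$ lies in $C\cap\mathcal O_i$, and each of its points is cut off from the others by a half-space that misses $C\cap\mathcal O_{i'}$ for all $i'\neq i$. It follows that any union of sets $Y_i\in\mathcal L_i$ belongs to $\cF(C)$, and (Z2) applies.

For small $\delta$ there is at least one affine chart, since $\Omega(C)>0$. Give one of them the index $0$, and put $Z^0(\lambda)=Z_\lambda(\mathcal L_0)$ and $Z^1(\lambda)=\prod_{i\neq0}Z_\lambda(\mathcal L_i)$. The bound on the coefficients of $Z^0$ comes from Lemma~\ref{lem-model}. By \eqref{eq-chart-rate}, (c) and \eqref{eq-sigma}, $\lambda^{-\alpha}\log Z^1(\lambda)$ tends to $\gamma(1-2\delta)^d\sum_{i\neq0}\sigma_i=\gamma\,\Omega(C)+O(\delta)$. In both parts, it remains to choose $\delta$ small.
\end{proof}

\section{Proof of Theorem~\ref{thm-limit} and Corollary~\ref{cor-stab}}
\label{secLimit}

\begin{proof}[Proof of Theorem~\ref{thm-limit}]
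Let $\mathcal C$ be a nonempty closed family of nonempty compact convex subsets of $K$, and let $\cF_{\mathcal C}$ consist of those $Y\in\cF(K)$ for which $\conv Y\in\mathcal C$. By Blaschke's selection theorem, finitely many of the neighbourhoods from Proposition~\ref{prop-local}(i) cover $\mathcal C$. Hence, if $b>\gamma\max_{\mathcal C}\Omega$, then $Z_\lambda(\cF_{\mathcal C})\leq\exp(b\lambda^\alpha)$ for large $\lambda$. Using $a_N\leq\lambda^{-N}Z_\lambda$ with $\alpha b\lambda^\alpha=N$, we conclude that
\begin{equation}\label{eq-limsup}
\limsup_{N\to\infty}N^{1/\alpha}a_N(\cF_{\mathcal C})^{1/N}\leq\Big(e\alpha\gamma\max_{\mathcal C}\Omega\Big)^{1/\alpha}.
\end{equation}

For the lower bound, apply Proposition~\ref{prop-local}(ii) to a convex body $C\subseteq K$ with $\Omega(C)=\Omega^*(K)$. Write $Z^1(\lambda)=\sum_Mu_M\lambda^M$, and let $b>0$ now be the limit of $\lambda^{-\alpha}\log Z^1(\lambda)$. Fix a small $\tau>0$, and for given $N$ define $\nu$ and $\lambda$ by
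$$\nu=\alpha b\lambda^\alpha=\frac N{1+\tau}.$$
For fixed $s>0$ and $N\to\infty$, we have
\begin{align*}
\sum_{M>(1+\tau)\nu}u_M\lambda^M&\leq e^{-s(1+\tau)\nu}Z^1(e^s\lambda)=Z^1(\lambda)\exp\Big(\nu\Big[\frac{e^{\alpha s}-1}\alpha-s(1+\tau)+o(1)\Big]\Big),\\
\sum_{M<(1-\tau)\nu}u_M\lambda^M&\leq e^{s(1-\tau)\nu}Z^1(e^{-s}\lambda)=Z^1(\lambda)\exp\Big(\nu\Big[\frac{e^{-\alpha s}-1}\alpha+s(1-\tau)+o(1)\Big]\Big).
\end{align*}
If $s$ is small, both brackets have a negative limit. Hence some $M$ with $(1-\tau)\nu\leq M\leq N$ satisfies $u_M\lambda^M\geq\exp(\nu/\alpha-o(N))$. The missing $j=N-M\leq2\tau\alpha b\lambda^\alpha$ points are supplied by $Z^0$: if $2\tau\alpha b\leq\beta_0^\alpha$, then the $j$th term of $Z^0(\lambda)$ is at least $1$. Therefore
$$a_N(\cF(K))\,\lambda^N\geq\exp(\nu/\alpha-o(N)).$$
Taking $N$th roots, and letting $N\to\infty$ and then $\tau\to0$, gives $\liminf N^{1/\alpha}a_N(\cF(K))^{1/N}\geq(e\alpha b)^{1/\alpha}$. Here $b\geq\gamma\,\Omega^*(K)-\varepsilon$ with $\varepsilon>0$ arbitrary. Together with \eqref{eq-limsup}, this yields
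\begin{equation}\label{eq-lim}
\lim_{N\to\infty}N^{1/\alpha}a_N(\cF(K))^{1/N}=\big(e\alpha\gamma\,\Omega^*(K)\big)^{1/\alpha}.
\end{equation}
Since $p_N(K)=N!\,|K|^{-N}a_N(\cF(K))$, Stirling's formula gives the first assertion, with $c_n=e^{-1}(e\alpha\gamma)^{1/\alpha}$.

For the second assertion, let $\mathcal C$ consist of the compact convex subsets of $K$ whose distance from every maximizer is at least $\varepsilon$. We may assume that this compact family is nonempty. Upper semicontinuity gives $\max_{\mathcal C}\Omega<\Omega^*(K)$. By \eqref{eq-limsup} and \eqref{eq-lim}, the conditional probability $a_N(\cF_{\mathcal C})/a_N(\cF(K))$ tends to zero.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-stab}]
For convex bodies $C$ and $K$ with $o$ in the interior of $K$, one has
$$\Omega(C)^{n+1}\leq n^{n+1}\,V(C[n-1],K)^n\,|K^\circ|$$
(see \cite{Lut} and \cite[Section~10.5]{Sch}). If $C\subseteq K$, then the mixed volume is at most $|K|$. Hence
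$$\frac{\Omega^*(K)^{n+1}}{|K|^{n-1}}\leq n^{n+1}\,|K|\cdot|K^\circ|,$$
with equality for $K=B_2^n$. The first inequality of the corollary now follows from Theorem~\ref{thm-limit}. The second one is \cite[Theorem~1.6]{BPS}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ASS}
S. Artstein-Avidan, S. Sadovsky, R. Sanyal:
Geometric inequalities for anti-blocking bodies.
Commun. Contemp. Math., 25 (2023).

\bibitem{Bar99}
I. B\'ar\'any:
Sylvester's question: the probability that $n$ points are in convex position.
Ann. Probab., 27 (1999), 2020--2034.

\bibitem{Bar01}
I. B\'ar\'any:
A note on Sylvester's four-point problem.
Studia Sci. Math. Hungar., 38 (2001), 73--77.

\bibitem{Bla}
W. Blaschke:
\"Uber affine Geometrie XI: L\"osung des ``Vierpunktproblems'' von Sylvester aus der Theorie der geometrischen Wahrscheinlichkeiten.
Leipziger Berichte, 69 (1917), 436--453.

\bibitem{BPS}
K.J. B\"or\"oczky, K. Patsalos, C. Saroglou:
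On Ball's conjectured Santal\'o-type inequality.
arXiv:2602.20325.

\bibitem{CFS}
T. Chappell, T. Friedl, R. Sanyal:
Two double poset polytopes.
SIAM J. Discrete Math., 31 (2017), 2378--2413.

\bibitem{Efr}
B. Efron:
The convex hull of a random set of points.
Biometrika, 52 (1965), 331--343.

\bibitem{Gro73}
H. Groemer:
On some mean values associated with a randomly selected simplex in a convex set.
Pacific J. Math., 45 (1973), 525--533.

\bibitem{Gro74}
H. Groemer:
On the mean value of the volume of a random polytope in a convex set.
Arch. Math. (Basel), 25 (1974), 86--90.

\bibitem{Leh}
J. Lehec:
Partitions and functional Santal\'o inequalities.
Arch. Math. (Basel), 92 (2009), 89--94.

\bibitem{LuR}
M. Ludwig, M. Reitzner:
A characterization of affine surface area.
Adv. Math., 147 (1999), 138--172.

\bibitem{Lut}
E. Lutwak:
Extended affine surface area.
Adv. Math., 85 (1991), 39--68.

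\bibitem{Mar}
J.-F. Marckert:
The probability that $n$ random points in a disk are in convex position.
Braz. J. Probab. Stat., 31 (2017), 320--337.

\bibitem{MaR}
J.-F. Marckert, S. Rahmani:
Around Sylvester's question in the plane.
Mathematika, 67 (2021), 860--884.

\bibitem{Pre}
A. Pr\'ekopa:
On logarithmic concave measures and functions.
Acta Sci. Math. (Szeged), 34 (1973), 335--343.

\bibitem{Sak}
S. Saks:
Theory of the Integral, second edition.
Monografie Matematyczne 7, Warsaw, 1937.

\bibitem{Sch}
R. Schneider:
Convex Bodies: The Brunn-Minkowski Theory, second edition.
Cambridge University Press, 2014.

\bibitem{Val95}
P. Valtr:
Probability that $n$ random points are in convex position.
Discrete Comput. Geom., 13 (1995), 637--643.

\bibitem{Val96}
P. Valtr:
The probability that $n$ random points in a triangle are in convex position.
Combinatorica, 16 (1996), 567--573.

\end{thebibliography}
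\end{document}
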